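\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{cor}{Corollary}

\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title[Moments of Hecke $L$-functions of a number field]{The sixth and twelfth moments of Hecke $L$-functions of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We bound moments of the Hecke $L$-functions of an arbitrary number field, averaged over the Gr\"ossencharacters of fixed modulus whose archimedean parameters lie in a box of volume $T$. We show that the twelfth moment is $O(T^{2-\delta})$ for some $\delta>0$, and that the sixth moment is $O(T^{36/29+\eps})$. For fields other than $\mathbb Q$, the exponents previously available were $7/3$ and $4/3$.
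\end{abstract}
\maketitle

\section{Introduction}
\noindent
Let $K$ be a number field of degree $n$, fix an integral ideal $\mathfrak q$, and consider the moments
\begin{equation}\label{eq:Mk}
M_k(\mathbf T)=\int_{|\tau_v(\chi)|\le T_v\ (v\mid\infty)}|L(1/2,\chi)|^k\,d\chi
\end{equation}
over the unitary Hecke characters $\chi$ modulo $\mathfrak q$. These characters have the form $\chi_0\lambda_1^{m_1}\cdots\lambda_{n-1}^{m_{n-1}}\mathrm N^{-it}$, with $\chi_0$ in a finite group, and $d\chi$ denotes summation over $\chi_0$ and $m\in\mathbb Z^{n-1}$ together with integration over $t\in\mathbb R$. The parameters $\tau_v(\chi)\in K_v$ are defined by writing the infinity type of $\chi$, near the identity, as
\[
\chi_\infty(x)=\prod_{v\mid\infty}\exp\bigl(2\pi i\Tr_{K_v/\mathbb R}(\tau_v\log x_v)\bigr).
\]
The vector $\tau(\chi)$ is an invertible linear function of $(m,t)$. Throughout, $T_v\ge1$ and
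\[
T=\prod_{v\mid\infty}T_v^{d_v},\qquad d_v=[K_v:\mathbb R].
\]
The family in \eqref{eq:Mk} has measure $O(T)$, and its members have analytic conductor $O(T)$. The Lindel\"of hypothesis predicts that $M_k(\mathbf T)\ll T^{1+\eps}$ for every $k$.

For $K=\mathbb Q$ and $\mathfrak q=(1)$ these are the moments of the Riemann zeta-function. Heath-Brown \cite{HB12} proved that $M_{12}\ll T^{2+\eps}$, which together with the fourth moment gives
\begin{equation}\label{eq:HB}
M_k\ll T^{1+(k-4)/8+\eps}\qquad(4\le k\le12).
\end{equation}
Recently de Faveri and Pandey \cite{FP} lowered the exponent for every $4<k\le12$. In particular, they showed that $M_6\ll T^{37/30+\eps}$.

Less is known for other fields. Sarnak \cite{Sarnak} proved that $M_4\ll T\log^4T$ for $\mathbb Q(i)$, and Watt \cite{Watt} gave a version weighted by a Dirichlet polynomial. Duke \cite{Duke} proved that $M_4\ll T(\log T)^{O(1)}$ for every $K$, when the $T_v$ are equal. The Weyl bound for Dedekind zeta-functions was proved by Heath-Brown \cite{HBDed}, and for Gr\"ossencharacters by S\"ohne \cite{Sohne}. For equal $T_v$ these results give
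\begin{equation}\label{eq:old}
M_k(\mathbf T)\ll T^{1+(k-4)/6+\eps}\qquad(k\ge4).
\end{equation}
We know of no improvement on \eqref{eq:old} for any $K\ne\mathbb Q$, and even the analogue of \eqref{eq:HB} appears to have been open.\footnote{Twelfth moment bounds are known for several families over $\mathbb Q$; see \cite{HK,Jutila,Nunes}. The Hecke $L$-functions of \cite{HK,Jutila} are those of cusp forms for the modular group.} In this article we prove \eqref{eq:HB} for every number field and every shape of box, and we improve it by a power for all $4<k\le12$. Implied constants may depend on $K$, $\mathfrak q$ and $\eps$.

\begin{thm}\label{thm:one}
For every number field $K$ and every $\eps>0$, we have
\[
M_k(\mathbf T)\ll
\begin{cases}
T^{1+\frac{7}{58}(k-4)+\eps},&4\le k\le 61/8,\\
T^{2-\frac{9}{70}(12-k)+\eps},&61/8\le k\le12.
\end{cases}
\]
In particular, $M_6(\mathbf T)\ll T^{36/29+\eps}$ and $M_8(\mathbf T)\ll T^{52/35+\eps}$.
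\end{thm}

\begin{thm}\label{thm:two}
There is a $\delta>0$, depending only on $n$, such that $M_{12}(\mathbf T)\ll T^{2-\delta}$.
\end{thm}

For the family studied by Sarnak and Watt this reads as follows.

\begin{cor}\label{cor:gauss}
Let $\lambda((\alpha))=(\alpha/|\alpha|)^4$ for non-zero $\alpha\in\mathbb Z[i]$. There is a $\delta>0$ such that, for $H\ge1$,
\[
\sum_{|m|\le H}\int_{-H}^H|L(1/2+it,\lambda^m)|^k\,dt\ll
\begin{cases}
H^{72/29+\eps},&k=6,\\
H^{4-\delta},&k=12.
\end{cases}
\]
\end{cor}

\begin{remark}
In Corollary \ref{cor:gauss}, the estimate \eqref{eq:old} would give the exponents $8/3$ and $14/3$. For the Riemann zeta-function our theorems give nothing new, as \cite{FP} is stronger.
\end{remark}

The outline of the proof comes from the rational case. As in \cite{HB12}, a large value of the $L$-function forces a large value of a sum whose phase is nearly a square root. We count the large values of that sum by the method of de Faveri and Pandey \cite[\S\S4--6]{FP}, who combine H\"older's inequality with a bound for additive energy modelled on one of Guth and Maynard \cite[\S11]{GM}.

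The additional difficulty is that an algebraic number can be large at one place and small at another. Every variable therefore has a shape as well as a size, and the phases may fail to oscillate at some places. We arrange each estimate as a product of local estimates, and use the arithmetic of $K$ only through the divisor bound and Lemma \ref{lem:lattice}. The count of integer points near a curve in \cite{FP} is replaced by the Fourier argument of Lemma \ref{lem:energy}, and exponent pairs are replaced by Lemma \ref{lem:vdC}.

\section{Proof of Theorem \ref{thm:one}}

We first fix notation. Put $K_\infty=\prod_{v\mid\infty}K_v$, $\psi_v(x)=\exp(2\pi i\Tr_{K_v/\mathbb R}x)$ and $\psi=\prod_v\psi_v$. We use the self-dual measures, and apply functions such as $\log$ coordinatewise. For $x\in K_\infty$ write
\[
\|x\|=\prod_v|x_v|^{d_v},\qquad \ang x=\prod_v(1+|x_v|)^{d_v}.
\]
A bold letter $\mathbf A=(A_v)$ is a vector of positive numbers, viewed also as an element of $K_\infty$, and the plain letter is $A=\|\mathbf A\|$. The inequality $|x|\le\mathbf A$ means that $|x_v|\le A_v$ for all $v$. A set is \emph{well-spaced} if any two of its points differ by at least $1$ in some coordinate.

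We assume that $T$ is large, that $\eps$ is small, and that $c>0$ is a constant which is sufficiently small in terms of $n$. We write $A\lap B$ for $A\ll T^{O_n(\eps)}B$, and $A\approx B$ for $A\lap B\lap A$. A quantity is \emph{negligible} if it is $O_C(T^{-C})$ for every $C$.

A \emph{test function} is a smooth function with bounded support and bounded derivatives of every order, uniformly in all parameters. Consider a family of test functions $w_i$ supported in a common box. Up to a negligible error, each $w_i$ is a linear combination, with bounded coefficients, of the same $T^{O(\eps)}$ test functions, all of which factor over the places. Indeed, by expanding in Fourier series one may use $\sup_i|\widehat w_i(j)|\,w_0(x)\psi(jx)$ with $|j|\le T^\eps$, where $w_0$ is a product cut-off for the box. We call this \emph{separating variables}.

A bounded function $f$ is \emph{band-limited} if its Fourier transform is supported in a fixed bounded set. Then $f$ is its own convolution with a fixed Schwartz function. Hence, for fixed $p\ge1$ and well-spaced $\W$,
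\begin{equation}\label{eq:band}
|f(x)|^p\ll\int|f(x+u)|^p\ang u^{-2}\,du,\qquad\sum_{s\in\W}|f(s)|^p\ll\int|f(u)|^p\,du .
\end{equation}
We fix an even Schwartz function $\phi\ge0$ on $K_\infty$ such that $\phi(x)\ge1$ for $|x|\le1$ and $\widehat\phi$ is supported in $|u|\le c/10$.

An \emph{ideal lattice of density} $N$ is a set $\Lambda=\eta\mathfrak a$, where $\eta\in K_\infty^\times$, $\|\eta\|=1/N$, and $\mathfrak a$ is one of finitely many fixed fractional ideals. Its dual $\Lambda^*=\eta^{-1}\mathfrak a^{-1}\mathfrak d^{-1}$ has density $1/N$; here $\mathfrak d$ is the different.

\begin{Lem}\label{lem:lattice}
Let $\Lambda$ be an ideal lattice of density $N$. Any box $|x-x_0|\le\mathbf A$ contains $O(1+NA)$ points of $\Lambda$, and the box $|x|\le\mathbf A$ contains $O(NA)$ non-zero points. If all $A_v\ge1$ and $0\le\theta\le1$, then
\begin{equation}\label{eq:latsum}
\sum_{\substack{0\ne\mu\in\Lambda^*\\|\mu|\le\mathbf A}}\ang\mu^{-\theta}\ll N^{-1}A^{1-\theta}\log^n(2A).
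\end{equation}
Moreover, $\Lambda$ has a basis all of whose coordinates have absolute value $\asymp N^{-1/n}$.
\end{Lem}

\begin{proof}
Every non-zero $x\in\Lambda$ has $\|x\|\gg1/N$. So a box whose volume is a small multiple of $1/N$ contains at most one point, whatever its shape. This gives the two counts. The bound \eqref{eq:latsum} follows on dividing each $1+|\mu_v|$ into dyadic ranges. Finally, by Dirichlet's unit theorem we may choose $\eta$ with $|\eta_v|\asymp N^{-1/n}$ for all $v$.
\end{proof}

The next lemma collects the forms of stationary phase that we need.

\begin{Lem}\label{lem:phase}
Let $w$ be a test function on $K_v$. The holomorphic functions below are assumed to be real on the real axis if $v$ is real.

\textup{(i)} Let $f$ be holomorphic, with $f'\ll\lambda$, within a fixed distance of the support of $w$. Then $\int w\,\psi_v(f)$ is $O_C((1+\lambda)^{-C})$ if $|f'|\gg\lambda$ on the support. It is $O((1+\lambda)^{-d_v/2})$ if $|f'|+|f''|\gg\lambda$ on the support.

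\textup{(ii)} Let $a\in\{-1,1/2,2\}$, let $\omega(y)=y^a+O(c)$ be holomorphic in $|y-1|<1/2$, and let $w$ be supported within $O(c)$ of $1$. For $s,z\in K_v$ with $|s|\ge1$,
\[
\int w(y)\psi_v\bigl(s(\omega(y)-zy)\bigr)\,dy=|s|^{-d_v/2}w_s(z)\psi_v(s\omega^*(z))+O_C\bigl((|s|+|sz|)^{-C}\bigr).
\]
Here $w_s$ is a test function supported within $O(c)$ of $a$, and $\omega^*(z)$ is the value of $\omega(y)-zy$ at its critical point near $1$.
\end{Lem}

\begin{proof}
At a complex place, the gradient of $\Tr f$ has length $2|f'|$ and its Hessian has eigenvalues $\pm2|f''|$. So at either kind of place the assertions follow from \cite[Theorems 7.7.1, 7.7.5 and 7.7.6]{Hormander} and a partition of unity.
\end{proof}

We now pass from $L$-functions to the sums
\[
S(\tau)=P^{-1/2}\sum_{\alpha\in\alpha_0+\mathfrak b}w(\alpha/\varpi)\,\psi\bigl(\tau\log(\alpha/\varpi)\bigr)\qquad(\tau\in K_\infty).
\]
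Here $\alpha_0+\mathfrak b\subset\mathcal O_K$ is one of finitely many cosets of ideals, $w$ is a test function supported in $|y-1|\le c$, $|\varpi_v|\asymp P^{1/n}$ for all $v$, and $1\ll P\lap T^{1/2}$. From now on, $R\ge1$ is the size of a well-spaced set of points $\tau$ satisfying
\begin{equation}\label{eq:large}
T_v\le1+|\tau_v|\le2T_v\quad(v\mid\infty),\qquad|S(\tau)|\ge V\ge1.
\end{equation}
Trivially $V\ll P^{1/2}\lap T^{1/4}$.

\begin{Lem}\label{lem:reduce}
We have
\begin{equation}\label{eq:fourth}
R\lap TV^{-4}.
\end{equation}
If $4\le k\le12$, $\theta\ge1$, and $RV^k\lap T^\theta$ for all $\mathbf T$, $S$, $V$ and $R$ as above, then $M_k(\mathbf T)\lap T^\theta$.
\end{Lem}

\begin{proof}
We have $S(\tau)^2=P^{-1}\sum_\beta a_\beta\psi(\tau\log(\beta/\varpi^2))$, where $\beta$ takes $O(P^2)$ values in $\mathcal O_K$, and $a_\beta\lap1$ by the divisor bound. Apply \eqref{eq:band} to $S(\tau)^2\phi(\tau/2\mathbf T)$ with $p=2$, and open the square. Only pairs with $|\beta_v-\beta'_v|\ll P^{2/n}/T_v$ survive. Thus Lemma \ref{lem:lattice} gives $RV^4\lap T(1+P^2/T)$, which proves \eqref{eq:fourth}.

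For the second claim, it is enough to treat primitive $\chi$ for which $\tau(\chi)$ lies in the dyadic region of \eqref{eq:large}. The approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} gives
\[
L(1/2,\chi)\ll1+\Bigl|\sum_{\mathfrak a}\frac{\chi(\mathfrak a)}{\sqrt{\mathrm N\mathfrak a}}\,f_\chi(\mathrm N\mathfrak a)\Bigr|,\qquad y^jf_\chi^{(j)}(y)\ll_{j,C}(1+yT^{-1/2})^{-C}.
\]
In each ideal class write $\mathfrak a=(\alpha)\mathfrak c^{-1}$, where $\mathfrak c$ is a fixed integral ideal coprime to $\mathfrak q$, and $\alpha\in\mathfrak c$ is determined up to units. The group $2^{\mathbb Z}\mathcal O_K^\times$ is discrete and cocompact in $K_\infty^\times$. Hence there is a $w_1\in C_c^\infty(K_\infty^\times)$ whose translates under this group sum to $1$.

Insert this partition, unfold the units, cut $w_1$ into pieces of small support, and fix $\alpha$ modulo $\mathfrak b=\mathfrak{qc}$. On each piece, $\chi(\mathfrak a)$ is a constant multiple of $\psi(\tau(\chi)\log(\alpha/\varpi))$. Pieces with $P>T^{1/2+\eps}$ are negligible. Removing $f_\chi$ by Fourier inversion in $\log(\alpha/\varpi)$, we find that
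\begin{equation}\label{eq:afe}
L(1/2,\chi)\ll1+\sum_S\int_{|u|\le T^\eps}|S(\tau(\chi)+u)|\,du,
\end{equation}
with $O(\log T)$ sums $S$ that do not depend on $\chi$.

The characters with $\tau(\chi)$ in a given unit box have measure $O(1)$. So, by H\"older's inequality, it remains to bound $\int|S|^k$ over $O(\log^nT)$ dyadic regions with parameters $\mathbf T'$ satisfying $T'\approx T$. Take the maximum of $|S|$ on each unit cell, and sort these maxima dyadically. Those below $1$ contribute $O(T')$, and the hypothesis applies to the others.
\end{proof}

We next turn large values of $S$ into large values of sums of the form
\begin{equation}\label{eq:D}
D(s)=\sum_{\substack{y\in y_0+\Lambda\\|y-1|\ll c}}b_y\,\psi(s\,\omega_\kappa(y)),\qquad\omega_\kappa(y)=\frac{\arsinh(\kappa\sqrt y)}{\kappa}.
\end{equation}
Here $\Lambda$ is an ideal lattice of density $N\ge1$, $|b_y|\le1$, and $\kappa\in K_\infty$ satisfies $|\kappa|\le c$. We set $\omega_0(y)=\sqrt y$. The following lemma plays the part of Atkinson's formula in \cite{HB12}.

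\begin{Lem}\label{lem:dual}
Suppose that $V\ge T^{1/9}$. Define $\gamma$ by $T^\gamma=V^2T^{-\eps}$, and put $G_v=T_v^\gamma$. There are $\rho\ge1$ and $X_v\ge G_v/c$ for which the following holds, with
\[
F_v=\max(1,T_v/X_v),\qquad J_v=\min\bigl(F_v,(T_vG_v)^{1/2}\bigr).
\]
There is a sum \eqref{eq:D} with $N\approx F/X$ and $|\kappa_v|\le1/X_v$, and a well-spaced set $\W$ in $|s|\le\mathbf J$, such that
\begin{equation}\label{eq:transfer}
|D(s)|\ge U\quad(s\in\W),\qquad U\approx\rho F^{1/2},\qquad R\lap\rho\,\frac{XF}{GJ}\,|\W|.
\end{equation}
Moreover, $F\gap X^2$.
\end{Lem}

\begin{proof}
Cut $K_\infty$ into cells of diameter $G_v$ at each place. For some $\rho\ge1$ there are $\gap R/\rho$ cells containing between $\rho$ and $2\rho$ of our points. Select one point $\tau$ from each of them. By \eqref{eq:band},
\[
\rho V^2\ll\int|S(\tau+u)|^2\phi(u/\mathbf G)^2\,du .
\]
Open the square as a sum over $\alpha$ and $\beta$. The diagonal is $O(G)$, which is $o(V^2)$. Off the diagonal put
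\[
h=\alpha-\beta,\qquad x=\frac{\alpha+\beta}{2h},\qquad\ell(x)=\log\frac{2x+1}{2x-1}=\log\frac\alpha\beta .
\]
The support of $\widehat{\phi^2}$ forces $|x_v|\ge4G_v/c$, and $\|h\|\ge1$ forces $|x_v|\le T^{O(1)}$.

Apply a smooth partition of unity in $x$, with $O(\log^nT)$ pieces of the form $|x/x_0-1|\le c$, and put $X_v=|x_{0,v}|$. For one such $x_0$, and for $\gap R/\rho$ of the selected points, we obtain
\begin{equation}\label{eq:Sigma}
\rho\lap P^{-1}\Bigl|\sum_h\ \sum_{z\in z_h+(hx_0)^{-1}\mathfrak b}w_h(z)\,\psi(\tau\ell(x_0z))\Bigr|.
\end{equation}
The $w_h$ are test functions supported in $|z-1|\le c$, and $h\in\mathfrak b$ satisfies $|h_v|\asymp P^{1/n}/X_v$. There are $O(P/X)$ such $h$, so that $X\ll P$. The inner lattice has density $\asymp P$.

Separate variables in the family $(w_h)$, and apply Poisson summation in $z$. At a cost of $T^{O(\eps)}$, both in \eqref{eq:Sigma} and in the number of points, the right-hand side becomes
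\begin{equation}\label{eq:Poisson}
\Bigl|\sum_{m\in\mathfrak d^{-1}}a_m\prod_v\int w_v(z)\,\psi_v\bigl(\tau_v\ell(x_{0,v}z)-m_vx_{0,v}z\bigr)\,dz\Bigr|.
\end{equation}
Here $a_m$ does not depend on $\tau$, and is bounded by a constant times the number of our $h$ for which $h\mathfrak b^{-1}$ divides $m\mathfrak d$. An ideal has $O(1)$ generators in the range of $h$. Thus $a_m\lap1$ for $0<\|m\|\le T^{O(1)}$, and $a_m\ll P$ in all cases.

Call $v$ \emph{active} if $F_v\ge T^\eps$. Since $F\ge T/X\gap T^{1/2}$, some place is active. Cover the selected points by $\lap F/J$ boxes, each centred at one of them, of radius $cJ_vX_v$ at the active places and $cX_v$ at the others. Keep the most populous box, and call its centre $\tau_0$. We examine the integrals in \eqref{eq:Poisson} one place at a time, omitting the subscript $v$ from elements of $K_v$.

Suppose that $v$ is not active. The integral is negligible unless $|mx_0|\le T^{2\eps}$. The functions $w_v(z)\psi_v((\tau-\tau_0)\ell(x_0z))$ are test functions, so separating variables removes the dependence on $\tau$. At such a place we put $y=1+T^{-3\eps}mx_0$ and $s=\kappa=0$.

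Suppose that $v$ is active, so that $|\tau/x_0|\asymp F_v$. Put
\[
y=-\frac{mx_0^2}{\tau_0},\qquad\kappa=\frac1{2x_0},\qquad\sigma=\sqrt{\frac\tau{\tau_0}},\qquad s=4\tau_0\kappa(\sigma-1).
\]
Then $ds/d\tau=2\kappa/\sigma$ and $|s|\le J_v$. By Lemma \ref{lem:phase}(ii) with $a=-1$, the integral is $F_v^{-d_v/2}w_\tau(y)\psi_v(f)$ up to a negligible error. Here $w_\tau$ is a test function supported within $O(c)$ of $1$, and $f$ is the critical value of $\tau\ell(x)-mx$. In particular, the term $m=0$ is negligible. At the critical point,
\[
\sinh^2\frac{\ell(x)}2=\frac1{4x^2-1}=-\frac m{4\tau}=\frac{\kappa^2y}{\sigma^2}.
\]
Since $\partial f/\partial\tau=\ell(x)$, it follows that
\[
\frac{\partial f}{\partial s}=\omega_{\kappa/\sigma}(y)=\omega_\kappa(y)+O\Bigl(\frac{J_v}{F_vX_v^2}\Bigr).
\]
Now $J_v^2\le T_vG_v\le F_vX_v^2$. Hence $f-f|_{s=0}-s\,\omega_\kappa(y)$ is a bounded holomorphic function of $y$, and its exponential can be absorbed into $w_\tau$. We absorb $\psi_v(f|_{s=0})$ into $a_m$, and separate variables in the family $(w_\tau)$.

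As $m$ runs over $\mathfrak d^{-1}$, the vector $y$ runs over a translate of an ideal lattice of density $N\approx F/X$. We have therefore bounded \eqref{eq:Poisson} by $T^{O(\eps)}F^{-1/2}|D(s)|$, for one of $T^{O(\eps)}$ sums $D$ of the form \eqref{eq:D}. Keep the most popular $D$.

A box of sides $O(X_v)$ contains $O(X/G)$ selected points. So a proportion $\gg G/X$ of the remaining points have well-spaced images $s$. This proves \eqref{eq:transfer}. Finally, $T^{1/4}\lap U\ll1+N$, whence $N\ge1$ and $F^{1/2}\lap F/X$.
\end{proof}

In the next three lemmas, $D$ is any sum \eqref{eq:D}, and $\W$ is a well-spaced set of $W\ge1$ points in $|s|\le\mathbf J$ on which $|D(s)|\ge U\ge1$. We assume that all $J_v\ge1$ and that $N,J\le T^2$. Put
\[
Z_v=1+|\kappa_v|^2J_v,\qquad E=\#\{(s_1,s_2,s_3,s_4)\in\W^4:|s_1+s_2-s_3-s_4|\le1\}.
\]
Let $w=\prod_vw_v\ge0$ be a test function, supported within $O(c)$ of $1$, that majorises the range of $y$ in \eqref{eq:D}. The inverse of $\omega=\omega_\kappa$ is
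\[
Y(\xi)=\kappa^{-2}\sinh^2(\kappa\xi)=\xi^2+O(|\kappa|^2).
\]
Poisson summation gives, with a constant $c_\Lambda\asymp1$,
\begin{equation}\label{eq:Gram}
\Gamma(u):=\sum_{y\in y_0+\Lambda}w(y)\psi(u\,\omega(y))=c_\Lambda N\sum_{\mu\in\Lambda^*}\psi(\mu y_0)I_\mu(u),
\end{equation}
where
\[
I_\mu(u)=\int\widetilde w(\xi)\,\psi(u\xi-\mu Y(\xi))\,d\xi
\]
and $\widetilde w(\xi)=w(Y(\xi))\|Y'(\xi)\|$ is restricted to $\xi$ near $1$.

The function $I_\mu$ is band-limited, and it factors over the places. By Lemma \ref{lem:phase}(i), its factor at $v$ is $O((1+|u_v|+|\mu_v|)^{-d_v/2})$. The exponent $d_v/2$ may be replaced by any constant unless $|u_v|\asymp|\mu_v|$. Therefore Lemma \ref{lem:lattice} gives
\begin{equation}\label{eq:GramBound}
\Gamma(u)\lap N\ang u^{-2}+\ang u^{1/2}\qquad(|u|\le2\mathbf J).
\end{equation}
For such $u$ we may also restrict \eqref{eq:Gram} to $|\mu|\le T^\eps\mathbf J$, with a negligible error.

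\begin{Lem}\label{lem:energy}
We have $E\lap NW^3U^{-2}+(N^2+J^{3/2})^2\,WU^{-4}$.
\end{Lem}

\begin{proof}
Put $\Omega(\xi)=\sum_{s\in\W}\psi(s\xi)$. For a quadruple counted by $E$, \eqref{eq:band} gives
\[
U^2\le|D(s_4)|^2\ll\int|D(s_1+s_2-s_3+u)|^2\ang u^{-2}\,du,
\]
and each triple $s_1,s_2,s_3$ admits $O(1)$ values of $s_4$. Summing over all triples and opening the square, we obtain
\[
EU^2\ll\sum_{y,y'}w(y)w(y')\,|\Omega(\omega(y)-\omega(y'))|^3.
\]
Let $\Phi(\xi)=J\phi(\mathbf J\xi)^3$, which has integral $O(1)$. Applying \eqref{eq:band} to $x\mapsto\Omega(\xi+x/\mathbf J)\phi(x)$ shows that $|\Omega|^3\ll|\Omega|^3*\Phi$. Hence $EU^2\ll\int|\Omega|^3\nu$, where
\[
\nu(\xi)=\sum_{y,y'}w(y)w(y')\,\Phi(\xi-\omega(y)+\omega(y'))=\int\widehat\Phi(u)|\Gamma(u)|^2\psi(-u\xi)\,du .
\]
The integral of $\nu$ outside $|\xi|\le T^\eps$ is negligible. By \eqref{eq:Gram}, up to a negligible error,
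\[
\nu\ll N^2\sum_{|\mu|,|\mu'|\le T^\eps\mathbf J}|A_{\mu,\mu'}|*\Phi,
\]
where
\[
A_{\mu,\mu'}(\xi)=\int\widetilde w(\eta+\xi)\widetilde w(\eta)\,\psi\bigl(\mu'Y(\eta)-\mu Y(\eta+\xi)\bigr)\,d\eta .
\]
This vanishes unless $\xi$ is bounded. At a single place, put $f(\eta)=\mu Y(\eta+\xi)-\mu'Y(\eta)$ and $\lambda=|\mu-\mu'|+|\mu\xi|$. Then
\[
f'(\eta)=2(\mu-\mu')\eta+2\mu\xi+O(c^2\lambda),\qquad f''(\eta)=2(\mu-\mu')+O(c^2\lambda).
\]
Thus $|f'|+|f''|\asymp\lambda$, and $|f'|\asymp\lambda$ if $\mu=\mu'$. Multiplying the bounds of Lemma \ref{lem:phase}(i) over the places gives
\[
A_{\mu,\mu'}(\xi)\ll\ang{\mu-\mu'}^{-1/2},\qquad\int|A_{\mu,\mu}(\xi)|\,d\xi\ll\ang\mu^{-1}.
\]

By Lemma \ref{lem:lattice}, the term $\mu=\mu'=0$ and the terms $\mu\ne\mu'$ contribute
\[
\lap N^2+N^2(1+J/N)J^{1/2}/N\ll N^2+J^{3/2}
\]
to $\nu$ at every point. The terms $\mu=\mu'\ne0$ contribute a function whose integral is $\lap N$, by \eqref{eq:latsum} with $\theta=1$. For these terms we use $|\Omega|\le W$.

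On majorising the region $|\xi|\le T^\eps$ by $\phi(T^{-\eps}\xi)$, we see that the integrals of $|\Omega|^2$ and $|\Omega|^4$ over it are $\lap W$ and $\lap E$ respectively. Cauchy's inequality now gives
\[
EU^2\lap NW^3+(N^2+J^{3/2})W^{1/2}E^{1/2},
\]
and the lemma follows.
\end{proof}

\begin{Lem}\label{lem:L4}
If $|c_s|\le1$ and $|\mu|\le T^\eps\mathbf J$, then
\[
\int\Bigl|\sum_{s\in\W}c_sI_\mu(u-s)\Bigr|^4du\lap\ang\mu^{-1}Z^{1/2}E.
\]
\end{Lem}

\begin{proof}
Expand the fourth power. For a given quadruple put $\Delta=s_1+s_2-s_3-s_4$. The integral over $u$ is a product of local integrals
\[
Q_v=\int_{K_v}I_\mu(u-s_1)I_\mu(u-s_2)\overline{I_\mu(u-s_3)I_\mu(u-s_4)}\,du,
\]
where we again omit the subscript $v$. We claim that $Q_v$ is negligible unless $|\Delta|\lap Z_v$, and that
\begin{equation}\label{eq:Qv}
Q_v\lap(1+|\mu|)^{-d_v}(1+|\Delta|)^{-d_v/2}.
\end{equation}
If $|\mu|\le T^\eps$, this holds because $I_\mu(u)$ is bounded, and decays rapidly for $|u|\ge T^{2\eps}$.

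If $|\mu|>T^\eps$, then Lemma \ref{lem:phase}(ii) with $a=2$ lets us replace $I_\mu(u)$ by
\[
|\mu|^{-d_v/2}w_\mu(u/\mu)\,\psi_v(\mu g(u/\mu)),\qquad g'(z)=(Y')^{-1}(z)=\frac{\arsinh(\kappa z)}{2\kappa}.
\]
For bounded complex $z$ we have
\[
g''(z)=\tfrac12+O(c^2),\qquad g'''(z)\ll|\kappa|^2,\qquad g''''(z)=-\kappa^2\bigl(\tfrac12+O(c^2)\bigr).
\]
Substitute $u=s_1+\mu z$, and put $a_i=(s_1-s_i)/\mu$. The integrand vanishes unless all $a_i\ll1$. We find that $Q_v$ is $|\mu|^{-d_v}$ times the integral of a test function against $\psi_v(\Theta)$, where
\[
\Theta(z)=\mu\bigl(g(z)+g(z+a_2)-g(z+a_3)-g(z+a_4)\bigr).
\]
Since $a_3+a_4=a_2+\Delta/\mu$, we have
\[
\Theta(z)=\mu a_3a_4\int_0^1\!\!\int_0^1g''(z+ta_3+t'a_4)\,dt\,dt'-\Delta\int_0^1g'(z+a_2+t\Delta/\mu)\,dt .
\]
With $\lambda=\mu\kappa^2a_3a_4$, this gives
\[
\Theta'=-\Delta\bigl(\tfrac12+O(c^2)\bigr)+O(|\lambda|),\qquad\Theta''=-\lambda\bigl(\tfrac12+O(c^2)\bigr)+O(c^2|\Delta|).
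\]
Hence $|\Theta'|+|\Theta''|\asymp|\Delta|+|\lambda|$. Also $|\Theta'|\asymp|\Delta|$ once $|\Delta|$ exceeds a large multiple of $|\lambda|$, and $\lambda\lap Z_v$. The claim now follows from Lemma \ref{lem:phase}(i).

By Cauchy's inequality, $O(E)$ quadruples have $\Delta$ in any given unit box of $K_\infty$. The sum of $\ang\Delta^{-1/2}$ over the unit boxes with all $|\Delta_v|\lap Z_v$ is $\lap Z^{1/2}$. Together with \eqref{eq:Qv}, this proves the lemma.
\end{proof}

We can now count the large values of $D$. Over $\mathbb Q$, the first bound below is the Hal\'asz--Montgomery estimate used in \cite{HB12}, and the second is that of \cite[\S1.2]{FP}.

\begin{Lem}\label{lem:LV}
We have
\begin{align}
W&\lap N^2U^{-2}+N^4JU^{-6},\label{eq:LV1}\\
W&\lap N^2U^{-2}+(N^2J^{3/4}+NJ^{3/2})Z^{1/8}U^{-3}+N^{5/2}J^{3/2}Z^{1/4}U^{-5}.\label{eq:LV2}
\end{align}
\end{Lem}

\begin{proof}
Choose $|c_s|=1$ with $c_sD(s)=|D(s)|$. Cauchy's inequality in $y$ gives
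\begin{equation}\label{eq:Halasz}
W^2U^2\ll N\sum_{s,s'\in\W}c_s\overline{c_{s'}}\,\Gamma(s-s').
\end{equation}
The same holds for any subset of $\W$.

For any $J_1\ge1$, we can cut $\W$ into $O(1+J/J_1)$ subsets within which $\ang{s-s'}\ll J_1$. By \eqref{eq:GramBound}, the size $W_1$ of such a subset satisfies
\[
W_1^2U^2\lap N^2W_1+NJ_1^{1/2}W_1^2.
\]
Take $J_1=U^4N^{-2}T^{-C\eps}$ with $C$ large. The last term is then absorbed, and \eqref{eq:LV1} follows. If this $J_1$ is less than $1$, then \eqref{eq:LV1} follows from $W\ll J$ and $U\ll N$.

For \eqref{eq:LV2}, insert \eqref{eq:Gram} into \eqref{eq:Halasz}. The term $\mu=0$ contributes $O(N^2W)$. For $\mu\ne0$, H\"older's inequality, \eqref{eq:band} and Lemma \ref{lem:L4} give
\[
\sum_s\Bigl|\sum_{s'}\overline{c_{s'}}I_\mu(s-s')\Bigr|\lap W^{3/4}\ang\mu^{-1/4}Z^{1/8}E^{1/4}.
\]
Summing over $\mu$ by \eqref{eq:latsum}, we obtain
\[
W^2U^2\lap N^2W+NJ^{3/4}Z^{1/8}W^{3/4}E^{1/4}.
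\]
We insert Lemma \ref{lem:energy} and solve for $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Suppose that $V\ge T^{1/9}$, and apply Lemma \ref{lem:dual}. Put
\[
B=(T/G^3)^{1/2}\approx T^{1/2}V^{-3}.
\]
Whatever the shape of $\mathbf X$, we have
\begin{equation}\label{eq:shape1}
X\ge G,\qquad F\le T/G=G^2B^2,\qquad J\le(TG)^{1/2}=G^2B.
\end{equation}
Since $F\gap X^2$, it follows that $B\gap1$. At each place, both $F_v/J_v$ and $Z_v$ are $O(1+T_v^{(1-3\gamma)/2})$. The exponent here is the same for all $v$, so
\begin{equation}\label{eq:shape2}
F/J\lap B,\qquad Z\lap B.
\end{equation}

We substitute Lemma \ref{lem:LV} into \eqref{eq:transfer}, with $N\approx F/X$ and $U\approx\rho F^{1/2}$. Every resulting term contains a negative power of $\rho$, which we discard. By \eqref{eq:shape1} and \eqref{eq:shape2}, the bound \eqref{eq:LV1} gives
\begin{equation}\label{eq:twelfth}
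R\lap\frac FJ\cdot\frac F{GX}+\frac{F^2}{GX^3}\lap B^3+B^4\lap T^2V^{-12}.
\end{equation}
In the same way, \eqref{eq:LV2} gives
\begin{align*}
R&\lap\frac FJ\cdot\frac F{GX}+\Bigl(\frac FJ\Bigr)^{1/4}\frac{F^{5/4}Z^{1/8}}{GX}+\frac{(FJ)^{1/2}Z^{1/8}}G+\frac{FJ^{1/2}Z^{1/4}}{GX^{3/2}}\\
&\lap B^3+G^{1/2}B^{23/8}+GB^{13/8}+G^{1/2}B^{11/4}\\
&\lap T^{3/2}V^{-9}+T^{23/16}V^{-61/8}+T^{13/16}V^{-23/8}.
\end{align*}
The middle term in the last line is the largest when $T^{1/22}\le V\le T^{5/38}$. Combining this with \eqref{eq:fourth} and \eqref{eq:twelfth}, we conclude that
\begin{equation}\label{eq:three}
R\lap
\begin{cases}
TV^{-4},&V\le T^{7/58},\\
T^{23/16}V^{-61/8},&T^{7/58}\le V\le T^{9/70},\\
T^2V^{-12},&V\ge T^{9/70}.
\end{cases}
\end{equation}
These bounds agree at the two break points. The resulting bound for $RV^k$ is largest at $V=T^{7/58}$ if $4\le k\le61/8$, and at $V=T^{9/70}$ if $61/8\le k\le12$. Lemma \ref{lem:reduce} completes the proof.
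\end{proof}

\section{Proofs of Theorem \ref{thm:two} and Corollary \ref{cor:gauss}}

When $k=12$, the estimate \eqref{eq:three} saves nothing for $V\ge T^{9/70}$. In that range we need to improve the term $\ang u^{1/2}$ in \eqref{eq:GramBound}, and any power will do. We obtain one by applying van der Corput's method along lines in the dual lattice.

\begin{Lem}\label{lem:vdC}
There is a $\delta_0>0$, depending only on $n$, with the following property. Let $a\in\{-1,1/2\}$, and let $\omega=(\omega_v)$ with each $\omega_v$ as in Lemma \textup{\ref{lem:phase}(ii)}. Let $w$ be a test function on $K_\infty$ supported within $O(c)$ of $1$, and let $\Lambda$ be an ideal lattice of density $N\gg1$. If $NT^{1/200}\le\ang s\ll T$, then
\[
\sum_{y\in y_0+\Lambda}w(y)\,\psi(s\,\omega(y))\ll\ang s^{1/2}T^{-\delta_0}.
\]
\end{Lem}

\begin{proof}
Separate variables in $w$, and apply Poisson summation, with dual variable $\mu\in\Lambda^*$. Let $\mathcal V$ be the set of places with $|s_v|\ge T^\eps$; it is not empty. For $v\in\mathcal V$, put $z_v=\mu_v/s_v$ and use Lemma \ref{lem:phase}(ii). For $v\notin\mathcal V$, put $z_v=\mu_v$. At such a place the local integral has bounded derivatives in $z_v$, and decays rapidly for $|z_v|\ge T^{2\eps}$, so we may cut it into $T^{O(\eps)}$ translates of test functions.

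The variable $z$ runs over an ideal lattice $\Lambda'$ of density
\[
M=N^{-1}\prod_{v\in\mathcal V}|s_v|^{d_v}\approx\ang s/N,
\]
so that $M\ge T^{1/201}$. Up to a negligible error, our sum is $\lap N\ang s^{-1/2}|\Sigma|$, where
\[
\Sigma=\sum_{z\in\Lambda'}w_1(z)e^{2\pi if(z)},\qquad f(z)=\sum_{v\in\mathcal V}\Tr\bigl(s_v\omega_v^*(z_v)\bigr)+\text{(a linear form)},
\]
and $w_1$ is a translate of a test function. It suffices to show that $\Sigma\ll M^{1-\eta}$ for some $\eta>0$ depending only on $n$.

Put $Q=M^{1/n}$ and $A=\max_v|s_v|$, so that $Q\ll A\ll T$. Define the integer $r$ by
\[
Q^{-5/4}<AQ^{-r}\le Q^{-1/4}.
\]
Then $2\le r\le201n+2$. By Lemma \ref{lem:lattice}, there is a $b\in\Lambda'$ with $|b_v|\asymp1/Q$ for all $v$. For real $j$,
\[
\frac{d^r}{dj^r}f(z+jb)=AQ^{-r}g(z+jb),\qquad g(z)=\sum_{v\in\mathcal V}\Tr\Bigl(\frac{s_v}A(Qb_v)^r(\omega_v^*)^{(r)}(z_v)\Bigr).
\]

In a fixed disc about $a$, the function $\omega_v^*(z)$ is within $O(c)$ of $1/(4z)$ if $a=1/2$, and of $2\sqrt{-z}$ if $a=-1$. Since $c$ is small in terms of $n$, Cauchy's estimates give $|(\omega_v^*)^{(r+1)}|\gg1$. Considering a place with $|s_v|=A$, we see that $|\nabla g|\gg1$ near the support of $w_1$. The derivatives of $g$ are bounded there, so the set on which $|g|\le2Q^{-1/10}$ has measure $O(Q^{-1/10})$. Also $\Lambda'$ has a fundamental domain of diameter $O(1/Q)$. Hence only $O(MQ^{-1/10})$ points of $\Lambda'$ in the support satisfy $|g(z)|\le Q^{-1/10}$.

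Put $L=\lfloor Q^{4/5}\rfloor$. Averaging over the shifts $z\mapsto z+jb$ gives
\[
\Sigma=\frac1L\sum_{z\in\Lambda'}w_1(z)\sum_{j=1}^Le^{2\pi if(z+jb)}+O(MQ^{-1/5}).
\]
Suppose that $|g(z)|>Q^{-1/10}$. Since $g$ varies by $O(Q^{-1/5})$ along the segment, the $r$th derivative of the phase has a constant order of magnitude $\lambda$ there, with $Q^{-27/20}\ll\lambda\ll Q^{-1/4}$. With $p=2^{r-1}$, van der Corput's estimate \cite[Theorem 5.13]{Titchmarsh} shows that the inner sum is
\[
\ll L\lambda^{1/(2p-2)}+L^{1-2/p}\lambda^{-1/(2p-2)}\ll LQ^{-1/(8p)}.
\]
Thus $\Sigma\ll MQ^{-1/(8p)}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
If $V\le T^{8/63}$, then \eqref{eq:three} gives $RV^{12}\lap T^{2-1/144}$. Suppose that $V>T^{8/63}$, and keep the notation from the proof of Theorem \ref{thm:one}. Then $G\gap T^{16/63}$. We shall show that both terms in \eqref{eq:twelfth} may be replaced by $B^4T^{-\delta_0}$.

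Consider first the inner sum in \eqref{eq:Sigma}. It has the form in Lemma \ref{lem:vdC}, with $\omega(z)=x_0\ell(x_0z)$, $a=-1$, $s=\tau/x_0$ and a lattice of density $\asymp P$. We have $\ang s\asymp F$, and
\[
F/P\gap X^2T^{-1/2}\ge G^2T^{-1/2}\gap T^{1/126}.
\]
So Lemma \ref{lem:vdC} applies. There are $O(P/X)$ values of $h$, and therefore
\[
1\lap X^{-1}F^{1/2}T^{-\delta_0}\le BT^{-\delta_0}.
\]
It follows that $B^3\lap B^4T^{-\delta_0}$.

Next we sharpen \eqref{eq:LV1}. We have
\[
U^4/N^3\gap X^3/F\ge G^4/T\gap T^{1/63},
\]
so $U^4\ge N^3T^{1/100}$. Repeat the proof of \eqref{eq:LV1} with $J_1=U^4N^{-2}T^{\delta_0}$, and let $u$ be the difference of two points in the same subset. If $\ang u\le NT^{1/200}$, then \eqref{eq:GramBound} gives
\[
\Gamma(u)\lap N\ang u^{-2}+U^2N^{-1}T^{-1/400}.
\]
Otherwise, since $\ang u\ll J\le T$, Lemma \ref{lem:vdC} with $a=1/2$ gives
\[
\Gamma(u)\ll J_1^{1/2}T^{-\delta_0}=U^2N^{-1}T^{-\delta_0/2}.
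\]
Hence \eqref{eq:Halasz} again shows that each subset has size $\lap N^2U^{-2}$. Consequently
\[
W\lap N^2U^{-2}+N^4JU^{-6}T^{-\delta_0}.
\]

The calculation in \eqref{eq:twelfth} now gives
\[
R\lap B^3+B^4T^{-\delta_0}\lap T^{2-\delta_0}V^{-12}.
\]
By Lemma \ref{lem:reduce}, the theorem holds for any $\delta<\min(\delta_0,1/144)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gauss}]
The field $\mathbb Q(i)$ has one infinite place, with $d_v=2$, and $|\tau(\lambda^m\mathrm N^{-it})|\asymp|m|+|t|$. Apply Theorems \ref{thm:one} and \ref{thm:two} with $\mathfrak q=(1)$ and $T\asymp H^2$.
\end{proof}

\section{Discussion and further questions}

Taking $R=1$ in the proof of Theorem \ref{thm:two} and using \eqref{eq:afe}, we obtain the pointwise bound $L(1/2,\chi)\ll\ang{\tau(\chi)}^{1/6-\delta/12}$. This holds whatever the relative sizes of the archimedean parameters. Our $\delta$ is exponentially small in $n$, because Lemma \ref{lem:vdC} uses cancellation in only one direction of the lattice. The exponents in Theorem \ref{thm:one} do not depend on the field, and it would be interesting to have the same uniformity in Theorem \ref{thm:two}.

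Our sixth moment exponent is $5/4-1/116$, whereas \cite{FP} reaches $5/4-1/60$ for the Riemann zeta-function. That argument also keeps track of how the large values cluster, which over $\mathbb Q$ can be controlled by Iwaniec's estimate \cite{Iwaniec} for the fourth moment over many short intervals. An analogue of Iwaniec's estimate for boxes of arbitrary shape would be the natural route to the same exponent for all $K$.

Finally, we have kept $\mathfrak q$ fixed. When $\mathfrak q$ has many small prime factors, one may try to treat the places dividing $\mathfrak q$ as we have treated the infinite places, in the spirit of \cite{Nunes}. This would require non-archimedean versions of the local estimates in Lemmas \ref{lem:energy} and \ref{lem:L4}, which we have not proved.

\begin{thebibliography}{99}

\bibitem{Duke}
W.~Duke, \emph{Some problems in multidimensional analytic number theory}, Acta Arith. \textbf{52} (1989), 203--228.

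\bibitem{FP}
A.~de Faveri and M.~Pandey, \emph{The sixth moment of the Riemann zeta function}, arXiv:2610.01035.

\bibitem{GM}
L.~Guth and J.~Maynard, \emph{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552.

\bibitem{HB12}
D.~R. Heath-Brown, \emph{The twelfth power moment of the Riemann zeta-function}, Quart. J. Math. Oxford (2) \textbf{29} (1978), 443--462.

\bibitem{HBDed}
D.~R. Heath-Brown, \emph{The growth rate of the Dedekind zeta-function on the critical line}, Acta Arith. \textbf{49} (1988), 323--339.

\bibitem{Hormander}
L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{HK}
P.~Humphries and R.~Khan, \emph{The twelfth moment of Hecke $L$-functions in the weight aspect}, arXiv:2207.00543.

\bibitem{Iwaniec}
H.~Iwaniec, \emph{Fourier coefficients of cusp forms and the Riemann zeta-function}, S\'em. Th\'eor. Nombres Bordeaux (1979--1980), Exp. 18.

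\bibitem{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Jutila}
M.~Jutila, \emph{The twelfth moment of central values of Hecke series}, J. Number Theory \textbf{108} (2004), 157--168.

\bibitem{Nunes}
R.~M. Nunes, \emph{The twelfth moment of Dirichlet $L$-functions with smooth moduli}, Int. Math. Res. Not. (2021), no.~12, 9180--9202.

\bibitem{Sarnak}
P.~Sarnak, \emph{Fourth moments of Gr\"ossencharakteren zeta functions}, Comm. Pure Appl. Math. \textbf{38} (1985), 167--178.

\bibitem{Sohne}
P.~S\"ohne, \emph{On an upper bound for Hecke zeta-functions with Groessencharacters}, J. Number Theory \textbf{66} (1997), 225--250.

\bibitem{Titchmarsh}
E.~C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.

\bibitem{Watt}
N.~Watt, \emph{Weighted fourth moments of Hecke zeta functions with groessencharacters}, arXiv:1307.5333.

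\end{thebibliography}

\end{document}
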